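# Constraint satisfaction problems of bounded width can be solved in almost-linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a fixed finite structure $\mathbb A$, the problem $\mathrm{CSP}(\mathbb A)$ asks whether an input structure has a homomorphism to $\mathbb A$. The problems of bounded width are those solvable by local consistency checking. They include Horn-SAT and 2-SAT, which have linear-time algorithms, but the best bound we know of for the whole class is quadratic. We prove that every problem of bounded width can be decided, and a solution found, in deterministic time $N^{1+o(1)}$ on inputs of size $N$. For every other template, solving sparse linear equations modulo some prime reduces to $\mathrm{CSP}(\mathbb A)$ in linear time. For problems definable in symmetric Datalog we obtain the bound $O(N\log N)$. The proof combines absorption and pointing operations with the incremental maintenance of strong components.

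## 1. Introduction

Many problems in logic, graph theory and database theory ask for an assignment satisfying a list of local constraints. Once the allowed constraints are fixed by a finite relational structure $\mathbb A$, the *template*, such a problem takes the following form, denoted $\mathrm{CSP}(\mathbb A)$.

> INPUT: A finite structure $\mathbb X$ in the signature of $\mathbb A$.
> QUESTION: Does $\mathbb X$ map homomorphically to $\mathbb A$?

Bulatov [11] and Zhuk [26] proved the conjecture of Feder and Vardi [15] that each of these problems is in **P** or **NP**-complete. The dichotomy leaves open how fast the tractable problems can be solved.

The most familiar tractable templates are those of *bounded width*, which were characterized by Barto and Kozik [4]. Two of them have classical linear-time algorithms: Horn-SAT, by unit propagation [14], and 2-SAT, by the strong components of the implication digraph [1].

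For the class as a whole, the definition gives only a polynomial whose degree depends on the template. Barto [2] showed that $(2,3)$-minimality always suffices, which gives a cubic bound. Kozik [20] showed that singleton arc consistency suffices. With the algorithm of Bessière and Debruyne [9], this decides instances with $n$ variables and $m$ constraints in time $O(nm)$. We know of no subquadratic bound for the whole class, or even for all templates with a majority polymorphism. This leaves the following question.

**Question.** Does every CSP of bounded width have time exponent 1, as Horn-SAT and 2-SAT do?

A faster implementation of singleton arc consistency is unlikely to settle this (compare [18]). Given a graph, take Boolean variables $v_1,v_2,v_3$ for each vertex $v$, and clauses $u_1\to v_2$, $u_2\to v_3$, $u_3\to\neg v_1$ for each ordered pair of adjacent vertices. Singleton arc consistency removes the value 1 from $v_1$ exactly when $v$ lies in a triangle.

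In this paper we answer the question affirmatively. The algorithm also finds a solution, and it can maintain the yes/no answer while constraints are being added.

We use absorption and pointing operations, as does Bulín's proof [12] that tractable special oriented trees have bounded width. There, the template is reduced to a bipartite skeleton, and absorbing subuniverses are pushed along its edges. Where no absorption remains, one passes to a quotient along a functional edge relation and applies a weakly pointing operation. We make similar moves on a bipartite skeleton of the *input*, and charge the cost of each move to the domains it shrinks.

The consistency notion we use is that of a (weak) Prague instance, due to Barto and Kozik [4, 5]; see also Brady's notes [10]. The digraph on pairs (variable, set of values), the passage to generated subalgebras (Lemma 5.4) and the two reductions (Lemma 5.8) come from their work. We prove these facts again in the form we need. Our contribution has two parts:

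- The greatest Prague subinstance is computed by two deletion rules under which this digraph only *gains* arcs. This brings in the incremental algorithm of Chen, Kyng, Liu, Meierhans and Probst Gutenberg [13].
- A solution is extracted from that subinstance in time $O(N\log N)$, with no backtracking and no further consistency checking.

### Organization of the paper

Section 2 fixes terminology and Section 3 states the results. Section 4 lists the published theorems we use. Section 5 contains the proofs, and Section 6 discusses what remains open.

## 2. Preliminaries

### 2.1. Notation

We write $[n]=\{1,\dots,n\}$, and $S\triangle T$ for symmetric difference. Running times refer to the word RAM. The template is fixed, and hidden constants depend on it.

### 2.2. Relational structures

Structures are finite and have finite signatures. The *size* of a structure is the number of its elements plus the number of tuples in its relations. A template has *bounded width* if the unsatisfiable inputs of its CSP are definable in Datalog.

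The *core* of $\mathbb A$ is a smallest induced substructure to which $\mathbb A$ maps. It has the same CSP, and a homomorphism to the core is also a homomorphism to $\mathbb A$.

### 2.3. Algebras

A *polymorphism* of $\mathbb A$ is a homomorphism $\mathbb A^n\to\mathbb A$. It is *idempotent* if $t(a,\dots,a)=a$ for all $a$. We write $\operatorname{alg}\mathbb A$ for the algebra on $A$ whose operations are the idempotent polymorphisms.

Every algebra below is a quotient of a subalgebra of a finite power of $\operatorname{alg}\mathbb A$. Thus a term can be evaluated in all of them. A relation $R\subseteq B\times C$ is *subdirect* if it projects onto both $B$ and $C$. An algebra is *simple* if it has exactly two congruences.

A *Hagemann–Mitschke chain* [17] is a sequence of ternary terms $p_0,\dots,p_n$ satisfying
$$p_0(x,y,z)=x,\qquad p_i(x,x,y)=p_{i+1}(x,y,y),\qquad p_n(x,y,z)=z.$$

## 3. Running times & the main result

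**Theorem 3.1.** *Let $\mathbb A$ have bounded width. There is a deterministic algorithm which, given $\mathbb X$ of size $N$, finds a homomorphism $\mathbb X\to\mathbb A$ or reports that none exists, in time $N^{1+o(1)}$.*

*If the tuples of $\mathbb X$ arrive one at a time, the existence of a homomorphism can be decided after every arrival in total time $N^{1+o(1)}$.*

For a natural subclass the algorithm needs only elementary data structures.

**Theorem 3.2.** *Let $\mathbb A$ be a core of bounded width such that $\operatorname{alg}\mathbb A$ has a Hagemann–Mitschke chain. Then a homomorphism $\mathbb X\to\mathbb A$ can be found, or shown not to exist, in time $O(N\log N)$.*

By a theorem of Larose and Tesson [21], the hypothesis holds for every core whose unsatisfiable inputs are definable in symmetric Datalog.

Let $\mathrm{3LIN}_p$ be the satisfiability problem for linear equations over $\mathbb Z_p$ with at most three variables per equation. Wiedemann's method [25] solves it in roughly quadratic time, and we know of no almost-linear algorithm.

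**Corollary 3.3.** *For every template $\mathbb A$, either $\mathrm{CSP}(\mathbb A)$ is solvable in time $N^{1+o(1)}$, or $\mathrm{3LIN}_p$ reduces to it in linear time for some prime $p$. Consequently, if no $\mathrm{3LIN}_p$ is solvable in time $N^{1+o(1)}$, then $\mathrm{CSP}(\mathbb A)$ is solvable in that time if and only if $\mathbb A$ has bounded width.*

Theorem 3.1 also applies to every class in which the templates that are not **NP**-complete are known to have bounded width. Examples are $\mathbb H$-coloring for special trees [12] and list $\mathbb H$-coloring for arbitrary digraphs [19]. Each such problem is therefore **NP**-complete or solvable in almost-linear time.

## 4. Algebraic and algorithmic tools

A *weak near-unanimity* operation is an idempotent operation $w$ with
$$w(y,x,\dots,x)=w(x,y,x,\dots,x)=\dots=w(x,\dots,x,y).$$
Following [23], a finite idempotent algebra is *Taylor* if it has such a term of some arity at least 2. It is $\mathrm{SD}(\wedge)$ if it has such terms of all sufficiently large arities. Both properties pass to subalgebras, finite powers and quotients.

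**Theorem 4.1** ([22, 23]). *If $\mathbb A$ is a core of bounded width, then $\operatorname{alg}\mathbb A$ is $\mathrm{SD}(\wedge)$.*

**Theorem 4.2** ([4]; see [7, 8] for this form). *If $\mathbb A$ does not have bounded width, then for some prime $p$ the template of $\mathrm{3LIN}_p$ is homomorphically equivalent to a pp-power of $\mathbb A$.*

A *pp-power* is a structure on some $A^k$ whose relations are defined in $\mathbb A$ by existentially quantified conjunctions of atomic formulas.

### 4.1. Pointing operations

**Theorem 4.3** ([6, Theorem 1.3]). *Let $Q$ be a finite idempotent $\mathrm{SD}(\wedge)$ algebra. There are a term $t$ of some arity $n$, an element $q\in Q$ and tuples $\mathbf q^1,\dots,\mathbf q^n\in Q^n$ such that*
$$t(q^i_1,\dots,q^i_{i-1},s,q^i_{i+1},\dots,q^i_n)=q\qquad\text{for all } i\in[n],\ s\in Q.$$

We say that $t$ *weakly points* $Q$ to $q$.

### 4.2. Absorbing subuniverses

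A nonempty subuniverse $S$ of $D$ *absorbs $D$ via $t$* if $t$ takes a value in $S$ whenever at most one of its arguments lies outside $S$.

Suppose that $R$ is a subdirect subuniverse of $D\times D'$ and $S$ absorbs $D$ via $t$. Then the set of $R$-neighbours of $S$ absorbs $D'$ via $t$: choose a neighbour for each argument and apply $t$ to the resulting pairs. In particular, preimages of absorbing subuniverses under surjective homomorphisms are absorbing.

**Theorem 4.4** (Absorption Theorem, [3, Theorem 2.3]). *Let $B,C$ be finite idempotent algebras with a common weak near-unanimity term, neither having a proper absorbing subuniverse. If a subdirect subuniverse $R$ of $B\times C$ is connected as a bipartite graph, then $R=B\times C$.*

**Corollary 4.5.** *Let $B,C$ be as in Theorem 4.4, with $B$ simple. Every subdirect subuniverse $R$ of $B\times C$ is either $B\times C$ or $\{(g(c),c):c\in C\}$ for a surjective homomorphism $g\colon C\to B$.*

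*Proof.* Lying in the same component of the bipartite graph $R$ is a congruence on $B$. If it is the full relation, Theorem 4.4 applies. If it is equality, each $c\in C$ has exactly one neighbour. ∎

### 4.3. Strong components

**Theorem 4.6** ([13]). *There is a deterministic algorithm that explicitly maintains the strong components of a digraph with at most $M$ vertices under at most $M$ arc insertions, in total time $M^{1+o(1)}$.*

Thus after each insertion we learn which components have merged. Parallel arcs can be avoided by subdividing them.

We also use a standard device, which we call *relabelling*. To maintain a partition of $M$ items under merges, store with each item the name of its part, and rename the items of the smaller part at each merge. Every item is renamed at most $\log_2M$ times.

## 5. The proof

Fix a template $\mathbb A$ of bounded width. We may assume that it is a core and that its relations are nonempty. By Theorem 4.1, all algebras below are $\mathrm{SD}(\wedge)$ with common weak near-unanimity terms.

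### Structure of the proof

- In **5.1** we replace the input by a binary instance of linear size.
- In **5.2** we show that two deletion rules compute its greatest Prague subinstance, and that this subinstance consists of subuniverses.
- In **5.3** we implement the rules in almost-linear time.
- In **5.4** we shrink a Prague instance by absorption or by pointing.
- In **5.5** we carry out all the shrinking in time $O(N\log N)$, and deduce Theorem 3.1 and Corollary 3.3.
- In **5.6** we replace strong components by undirected components and prove Theorem 3.2.

### 5.1. Reduction to binary instances

An *instance* $I$ is built on a finite loopless multigraph, whose vertices are called *variables*. Each variable $x$ has an algebra $A_x$ and a *domain* $D_x\subseteq A_x$. Each edge gives two *steps*, $e$ from $x$ to $y$ and $e^{-1}$ from $y$ to $x$. The step $e$ carries a relation $R_e\subseteq D_x\times D_y$, and $e^{-1}$ carries its converse. A *solution* chooses an element of each domain so that all the relations are satisfied.

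A *subinstance* has the same multigraph and algebras, with domains and relations replaced by subsets. An instance is *subdirect* if its domains are nonempty and its relations are subdirect. It is *algebraic* if its domains and relations are subuniverses.

Given $\mathbb X$, define $I_{\mathbb X}$ as follows.

- Each element $x$ of $\mathbb X$ is a variable, with $A_x=\operatorname{alg}\mathbb A$.
- Each tuple $(x_1,\dots,x_k)\in R^{\mathbb X}$ gives a variable $y$, with $A_y=R^{\mathbb A}$. For each $i\in[k]$, an edge from $y$ to $x_i$ carries the relation $\{(\mathbf a,a_i):\mathbf a\in R^{\mathbb A}\}$.
- Every domain is the whole algebra.

This instance is algebraic and has $O(N)$ variables and edges. Its algebras come from a fixed finite list, and its solutions correspond to the homomorphisms $\mathbb X\to\mathbb A$. From now on we work with its subinstances.

A *pattern* is a nonempty walk in the multigraph, written as a sequence of steps. We write $p+q$ for concatenation and $-p$ for reversal. For $S\subseteq A_x$ and a step $e$ from $x$, put
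$$S+e=\{b:(a,b)\in R_e\text{ for some }a\in S\}.$$
Define $S+p$ by iteration.

Extend a closed pattern $p=(e_1,\dots,e_\ell)$ periodically, so that for every integer *position* $w$ the step $e_w$ goes from $x_{w-1}$ to $x_w$. A *run from $c$ at $u$ to $d$ at $v$* is a sequence $c=c_u,\dots,c_v=d$ with $(c_{w-1},c_w)\in R_{e_w}$ for $u<w\le v$. In an algebraic instance, a term applied position by position to runs gives a run.

Let $G_p(I)$ be the following undirected graph. Its vertices are the pairs $(x,a)$ with $x$ visited by $p$ and $a\in D_x$. It joins $(x,a)$ to $(y,b)$ whenever $(a,b)\in R_e$ for a step $e$ of $p$ from $x$ to $y$.

**Definition 5.1.** A subdirect instance $I$ is *Prague* if the following holds for every closed pattern $p$, of length $\ell$, and all positions $u,v$. Whenever $(x_u,c)$ and $(x_v,d)$ lie in one component of $G_p(I)$, there is a run from $c$ at $u$ to $d$ at $v+k\ell$ for all sufficiently large $k$.

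A solution, viewed as a subinstance with one-element domains and relations, is Prague.

### 5.2. The greatest Prague subinstance

A *literal* is a pair $(x,S)$ with $S\subseteq A_x$. The *implication digraph* $\Gamma(I)$ has the literals as vertices. For each step $e$ from $x$ to $y$, it has an arc *along $e$* from $(x,S)$ to $(y,T)$ whenever $S+e\subseteq T$.

We allow all subsets of $A_x$, regardless of the current domain. Hence the vertex set is fixed, and *deleting elements or pairs from $I$ never removes an arc from $\Gamma(I)$.*

We use two rules.

- **(R1)** If $(x,S)$ and $(x,T)$ lie in one strong component, delete $S\triangle T$ from $D_x$, together with all pairs using the deleted elements.
- **(R2)** If an arc along $e$ from $(x,S)$ to $(y,T)$ lies inside a strong component, delete from $R_e$ all pairs $(a,b)$ with $a\notin S$ and $b\in T$.

The first lemma shows that the rules never damage a Prague subinstance.

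**Lemma 5.2.** *Let $J$ be a Prague subinstance of $I$, and let $(x,S)$ and $(y,T)$ lie in one strong component of $\Gamma(I)$.*

1. *If $x=y$, then $S$ and $T$ contain the same elements of the domain of $x$ in $J$.*
2. *If there is an arc along $e$ from $(x,S)$ to $(y,T)$, then $a\in S\iff b\in T$ for every pair $(a,b)$ in the relation of $e$ in $J$.*

*Proof.* In (1) we may assume $S\ne T$. In both cases there are patterns $p$ from $x$ to $y$ and $q$ from $y$ to $x$ with $S+p\subseteq T$ and $T+q\subseteq S$. In (2) we take $p=e$. These inclusions hold in $I$, and therefore in $J$.

Suppose that $(x,a)$ and $(y,b)$ lie in one component of $G_{p+q}(J)$. Since $J$ is Prague, for large $k$ we have
$$b\in\{a\}+k(p+q)+p\qquad\text{and}\qquad a\in\{b\}+k(q+p)+q.$$
Hence $a\in S\iff b\in T$. For (1) take $a=b$, and for (2) take the given pair. ∎

**Lemma 5.3.** *If the domains of $I$ are nonempty and neither rule deletes anything, then $I$ is Prague.*

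*Proof.* Let $e$ go from $x$ to $y$, and suppose that $a\in D_x$ has no $R_e$-neighbour. Then $\Gamma(I)$ contains the closed walk
$$(x,\{a\})\to(y,\emptyset)\to(x,\emptyset)\to(y,\emptyset)\to(x,\{a\}),$$
and (R1) deletes $a$. So $I$ is subdirect.

Fix a closed pattern $p$ of length $\ell$, a position $u$ and $c\in D_{x_u}$. Put $S_u=\{c\}$ and $S_w=S_{w-1}+e_w$ for $w>u$. These are nonempty subsets of the domains.

The sequence $(w\bmod\ell,\,S_w)$ is eventually periodic. So for large $w$ all the literals $(x_w,S_w)$ lie in one strong component. By (R1), the set $S_w$ then depends only on the variable $x_w$; denote it by $S(x_w)$. By (R2), for every step $e$ of $p$ from $x$ to $y$ and every $(a,b)\in R_e$, we have $a\in S(x)\iff b\in S(y)$.

Thus $\{(x,a):a\in S(x)\}$ is a union of components of $G_p(I)$. It meets the component of $(x_u,c)$, so it contains every vertex $(x_v,d)$ of that component. This means that $d\in S_{v+k\ell}$ for all large $k$, as required. ∎

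A single application of a rule need not leave subuniverses behind. The next lemma will show that the final result nevertheless consists of subuniverses. For an instance $J$, let $\overline J$ be obtained by replacing each domain and relation by the subuniverse it generates.

**Lemma 5.4.** *If $J$ is Prague, then so is $\overline J$.*

*Proof.* Projections commute with generation, so $\overline J$ is subdirect. Fix a closed pattern $p$ of length $\ell$. Write $(u,c)\rightsquigarrow(v,d)$ if $\overline J$ has a run from $c$ at $u$ to $d$ at $v+k\ell$ for all large $k$. By periodicity, this relation is transitive.

Let $e$ or $e^{-1}$ occur in $p$, and let $u,v$ be any positions such that $e$ goes from $x_u$ to $x_v$. Take a pair $(c,d)$ in the relation of $e$ in $\overline J$, and write it as
$$(c,d)=t\big((c_1,d_1),\dots,(c_n,d_n)\big)$$
with all $(c_i,d_i)$ in the relation of $e$ in $J$. For all large $k$ and all $i$, there is a run in $J$ from $c_i$ at $u$ to $d_i$ at $v+k\ell$. Applying $t$ gives $(u,c)\rightsquigarrow(v,d)$.

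In the same way, writing $c$ as a term in elements of $J$ gives $(u,c)\rightsquigarrow(v,c)$ whenever $x_u=x_v$. The lemma follows by transitivity along a path in $G_p(\overline J)$. ∎

**Corollary 5.5.** *Apply the rules to $I_{\mathbb X}$, in any order, until nothing changes. If some domain becomes empty, there is no solution. Otherwise the result is the greatest Prague subinstance of $I_{\mathbb X}$, and it is algebraic.*

*Proof.* By Lemma 5.2, every Prague subinstance survives, and in particular every solution does. If no domain is empty, the result $J$ is Prague by Lemma 5.3, so it is the greatest Prague subinstance.

Since $I_{\mathbb X}$ is algebraic, $\overline J$ is a subinstance of it. It is Prague by Lemma 5.4. Hence $\overline J=J$. ∎

### 5.3. Computing the greatest Prague subinstance

**Lemma 5.6.** *The computation in Corollary 5.5 can be carried out in time $N^{1+o(1)}$. The same total time suffices to complete it after every arrival, when the tuples of $\mathbb X$ arrive one at a time.*

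*Proof.* Each variable has $O(1)$ literals, and each step has $O(1)$ possible arcs. So $\Gamma(I)$ always has $O(N)$ vertices and arcs. We maintain it in the data structure of Theorem 4.6.

*Updating the instance.* Whenever a relation changes, we test the possible arcs along its two steps and insert the new ones. Each relation changes $O(1)$ times. Deleting an element of $D_x$ requires a scan of the edges at $x$, and this happens $O(1)$ times for each $x$. Apart from the work inside the data structure, all this costs $O(N)$.

*Finding applications of the rules.* We keep names of strong components by relabelling. When a literal $(x,S)$ is renamed, we inspect the other literals of $x$ and the arcs at $(x,S)$. Any pair of literals or arc that now lies in one component is put into a queue, unless it has been queued before. We also inspect each arc when it is inserted. The total cost is
$$O\Big(\sum_x(1+\deg x)\log N\Big)=O(N\log N).$$

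*Applying them.* We process the queue until it is empty. Strong components only merge, so a queued application remains legitimate. Domains and relations only shrink, so an application never needs to be repeated. When the queue is empty, neither rule deletes anything.

The data structure receives $O(N)$ insertions and takes time $N^{1+o(1)}$. It is deterministic, so it does not matter that the insertions depend on its earlier answers.

For the second statement, a new tuple contributes one variable and $O(1)$ edges. We restrict the new relations to the current domains, insert their arcs, and continue. A Prague subinstance of the enlarged input restricts to a Prague subinstance of the earlier input, so the earlier deletions remain valid. The estimates above hold with the final degrees. If $N$ is not known in advance, we restart whenever the size doubles. ∎

### 5.4. Absorption and pointing reductions

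Throughout this subsection, $I$ is an algebraic Prague instance. The *trace* of a literal $(x,S)$ is $S\cap D_x$. We define *links* of two kinds:

- $(x,S)$ and $(y,T)$ are *linked along* a step $e$ from $x$ to $y$ if $a\in S\iff b\in T$ for all $(a,b)\in R_e$;
- two literals of the same variable are linked if they have the same trace.

The connected components of the graph of links are called *classes*.

A literal $(x,S)$ is *absorbing* if its trace is a proper absorbing subuniverse of $D_x$. An *exit* of $(x,S)$ is a step $e$ from $x$ to some $y$ such that $S+e\neq D_y$ and $(x,S)$ is not linked to $(y,S+e)$ along $e$. An exit of a class is an exit of one of its literals.

**Lemma 5.7.**

1. *Literals of the same variable in the same class have the same trace.*
2. *If one literal of a class is absorbing via $t$, then all of them are. We then call the class absorbing.*
3. *If some domain has a proper absorbing subuniverse, then some absorbing class has no exit.*

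*Proof.* Replace every literal by the literal given by its trace. Links of the second kind become equalities, and links along steps give arcs in both directions. So the traces of a class lie in one strong component of $\Gamma(I)$, and (1) follows from Lemma 5.2(1) with $J=I$.

If $(x,S)$ and $(y,T)$ are linked along $e$, subdirectness gives $T\cap D_y=S+e$. It also shows that one trace is proper exactly when the other is. Now (2) follows from Section 4.2.

For (3), an exit $e$ of an absorbing literal $(x,S)$ gives an arc to the absorbing literal $(y,S+e)$. If every absorbing class had an exit, following exits would eventually repeat a class. The arc of some exit would then lie inside a strong component. By Lemma 5.2(2) it would be a link along $e$, a contradiction. ∎

Suppose that some domain has more than one element. We define a nonempty set $W$ of variables and proper subuniverses $D'_x$ of $D_x$ for $x\in W$. For $x\notin W$ we put $D'_x=D_x$. The instance $I'$ is obtained by restricting all relations to these domains. There are two cases.

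**(a) Absorption reduction.** Suppose that some domain has a proper absorbing subuniverse. Choose an absorbing class with no exit. Let $W$ be the set of its variables, and let $D'_x$ be the common trace of its literals at $x$. All the sets $D'_x$ absorb via one term $t$.

The instance $I'$ is subdirect. Indeed, let $e$ go from $x$ to $y$. If $x\notin W$, then $D'_x+e=D_y$. If $x\in W$, then $e$ is not an exit, so $D'_x+e$ is $D_y$ or $D'_y$. In every case it contains $D'_y$.

**(b) Pointing reduction.** Suppose that no domain has a proper absorbing subuniverse. Choose $x$ with $|D_x|>1$ and a surjective homomorphism $h\colon D_x\to Q$ onto a simple algebra. Then $Q$ has no proper absorbing subuniverse either. Let $t$, $q$ and $\mathbf q^1,\dots,\mathbf q^n$ be given by Theorem 4.3 for $Q$.

Consider pairs $(y,g)$, where $g\colon D_y\to Q$ is a surjective homomorphism. We may move from $(y,g)$ to $(z,g')$ along a step $e$ if $g(c)=g'(d)$ for all $(c,d)\in R_e$. Let $W$ be the set of variables occurring in pairs reachable from $(x,h)$.

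For each $s\in Q$, such a move links the two preimages of $s$. By Lemma 5.7(1), each $y\in W$ therefore occurs with only one homomorphism, which we call $h_y$. Put $D'_y=h_y^{-1}(q)$.

Call a step $e$ from $y$ to $z$ *rigid* if $y,z\in W$ and $h_y(c)=h_z(d)$ for all $(c,d)\in R_e$. Suppose that $y\in W$ and $e$ is not rigid. Apply Corollary 4.5 to $\{(h_y(c),d):(c,d)\in R_e\}$. Its second alternative would make $e$ rigid, so this relation is $Q\times D_z$. That is:
$$\text{for all } d\in D_z,\ s\in Q \text{ there is } c \text{ with } (c,d)\in R_e \text{ and } h_y(c)=s. \tag{$*$}$$

Again $I'$ is subdirect. Let $e$ go from $y$ to $z$, and let $d\in D'_z$. If $y\notin W$ or $e$ is rigid, every neighbour of $d$ lies in $D'_y$. Otherwise $(*)$ provides one that does.

**Lemma 5.8.** *In both cases, $I'$ is an algebraic Prague instance.*

*Proof.* Clearly $I'$ is algebraic, and we have seen that it is subdirect. Let $n$ be the arity of $t$. Fix a closed pattern $p$ of length $\ell$, and vertices $(x_u,c)$ and $(x_v,d)$ in one component of $G_p(I')$. They also lie in one component of $G_p(I)$.

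In case (b), if every step of $p$ is rigid, then every run of $I$ starting at $c$ stays in $I'$, and we are done. Otherwise choose $r>u$ such that $e_r$ is not rigid. In case (a), put $r=u+1$.

Since $I$ is Prague and its domains are finite, there is a positive multiple $L$ of $\ell$ with the following property. Whenever $(x_{r-1},a)$ and $(x_r,b)$ lie in one component of $G_p(I)$, there is a run of $I$ from $a$ at $r-1$ to $b$ at $r+L$.

Take any $k$ with $v+k\ell\ge r+nL$, and divide the positions into consecutive windows:
$$Z_0=[u,\,r-1],\qquad Z_i=[r+(i-1)L,\ r+iL-1]\quad(i\in[n]),\qquad Z_{n+1}=[r+nL,\ v+k\ell].$$
In case (b), put $q^0_j=q^{n+1}_j=q$ for all $j\in[n]$.

*Claim.* For every $j\in[n]$ there is a run $\rho^j$ of $I$ from $c$ at $u$ to $d$ at $v+k\ell$ such that, at every position $w\in Z_i$ with $i\neq j$:

- in case (a), $\rho^j_w\in D'_{x_w}$;
- in case (b), $h_{x_w}(\rho^j_w)=q^i_j$ whenever $x_w\in W$.

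*Proof of Claim.* Build the run forwards from $c$ through $Z_0,\dots,Z_{j-1}$, and backwards from $d$ through $Z_{n+1},\dots,Z_{j+1}$. In case (a) this is possible because $I'$ is subdirect.

In case (b), the values $c$ and $d$ meet the requirement. When we move to a variable outside $W$, any neighbour will do. A rigid step preserves the image in $Q$ and stays inside one window, because the steps between windows are copies of $e_r$. When we enter $W$, or move within it, by a non-rigid step, $(*)$ lets us choose the image in $Q$ freely.

The two loose ends are at positions $r+(j-1)L-1$ and $r+jL$. They are connected in $G_p(I)$ to $(x_u,c)$ and $(x_v,d)$ respectively, hence to each other. By the choice of $L$, they can be joined across $Z_j$. This proves the Claim.

Now $\rho=t(\rho^1,\dots,\rho^n)$ is a run of $I$ from $c$ to $d$, by idempotency. At positions in $Z_0\cup Z_{n+1}$ all arguments lie in $I'$. At a position in $Z_i$ with $i\in[n]$, only the $i$th argument is uncontrolled. In case (a), absorption puts the value in $I'$. In case (b), at a variable of $W$ its image in $Q$ is
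$$t(q^i_1,\dots,q^i_{i-1},s,q^i_{i+1},\dots,q^i_n)=q$$
for some $s\in Q$. So $\rho$ is a run of $I'$. ∎

### 5.5. Finding a solution

**Lemma 5.9.** *Given an algebraic Prague subinstance of $I_{\mathbb X}$, a solution can be found in time $O(N\log N)$.*

*Proof.* Apply the reductions of Section 5.4 until every domain is a singleton. By Lemma 5.8 the instance stays algebraic and Prague. The final instance is subdirect, so it is a solution.

Only finitely many algebras can occur as domains. The algorithm has a fixed table listing their absorbing subuniverses and, for each nontrivial one, a choice of $h$, $Q$ and $q$. It never evaluates a term.

For a reduction with variable set $W$, put $\|W\|=\sum_{x\in W}(1+\deg x)$. Every variable of $W$ loses an element of its domain, so each variable belongs to $O(1)$ of these sets. Hence the sum of $\|W\|$ over all reductions is $O(N)$. We show that each reduction costs $O(\|W\|)$, apart from the merging of classes.

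*The data.* Links persist when domains and relations shrink, so classes only merge. There are $O(N)$ literals and possible links. We maintain the classes by relabelling, at total cost $O(N\log N)$. With each class we store a list of its literals and the number of pairs (literal, exit) belonging to it. We also keep a doubly linked list $\mathcal L$ of the absorbing classes without exits. By Lemma 5.7(2), one literal suffices to test whether a class is absorbing.

*Choosing a reduction.* If $\mathcal L$ is nonempty, we take a class from it and read off the absorption reduction in time $O(|W|)$.

If $\mathcal L$ is empty, Lemma 5.7(3) shows that no domain has a proper absorbing subuniverse. We find a non-singleton domain with a pointer that passes through the variables once during the whole computation. A breadth-first search from it finds $W$ and the maps $h_y$ in time $O(\|W\|)$.

*Updating.* We restrict the domains in $W$ and the relations on their incident edges. New links arise only at these variables and along these edges. Whether a step is an exit of a literal depends only on the relation of that step, so exits change only along these edges too. We record the new links and adjust the exit counts, adding the counts when classes merge.

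Finally, we update membership in $\mathcal L$ for the classes containing a literal of a variable in or adjacent to $W$. No other class can have changed its status. Apart from relabelling, this takes time $O(\|W\|)$. ∎

*Proof of Theorem 3.1.* Construct $I_{\mathbb X}$ and apply Lemma 5.6. If a domain becomes empty, there is no homomorphism. Otherwise Corollary 5.5 gives an algebraic Prague subinstance, and Lemma 5.9 finds a solution.

In particular, a homomorphism exists exactly when no domain becomes empty. The statement about arriving tuples therefore follows from the second part of Lemma 5.6. ∎

*Proof of Corollary 3.3.* If the template has bounded width, use Theorem 3.1. Otherwise use Theorem 4.2. Replace each variable of the linear system by $k$ variables, and each equation by the corresponding fixed primitive positive formula. Then contract the connected components of the equality atoms. This takes linear time and produces an equivalent input of $\mathrm{CSP}(\mathbb A)$. ∎

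### 5.6. Templates with a Hagemann–Mitschke chain

Assume now that $\operatorname{alg}\mathbb A$ has a Hagemann–Mitschke chain. Then every compatible preorder $\le$ on one of our algebras is symmetric [17]. Indeed, if $a\le b$, then
$$b=p_0(b,b,a)=p_1(b,a,a)\le p_1(b,b,a)=p_2(b,a,a)\le\dots=p_n(b,a,a)=a.$$

We replace (R1) and (R2) by one undirected rule.

- **(U)** If $(x,S)$ and $(x,T)$ are connected by links along steps, delete $S\triangle T$ from $D_x$, together with all pairs using the deleted elements.

**Lemma 5.10.** *Apply (U) to $I_{\mathbb X}$ until nothing changes. Every solution survives. If no domain becomes empty, the result $I$ is an algebraic Prague instance.*

*Proof.* Call a subdirect instance *untwisted* if, for every closed pattern $r$ at a variable $x$ and every $a\in D_x$,
$$a\in\{a\}+k(r-r)+r\quad\text{for some }k\ge0.$$
The same then holds for all larger $k$, since $a\in\{a\}+r-r$. Solutions are untwisted.

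*Untwisted subinstances survive.* A path of links from $(x,S)$ to $(x,T)$ gives a closed pattern $r$ with $S+r\subseteq T$ and $T-r\subseteq S$. In an untwisted subinstance, each element of $S$ therefore lies in $T$. The converse follows using $-r$.

*The result $I$ is untwisted.* If $a\in D_x$ has no neighbour along a step to $y$, then $(x,\{a\})$ and $(x,\emptyset)$ are both linked to $(y,\emptyset)$, and (U) deletes $a$. So $I$ is subdirect.

Given $r=(e_1,\dots,e_\ell)$ and $a$, let $S$ be the eventual value of the increasing sequence $\{a\}+k(r-r)$. Then $S+r-r=S$. Put $S_i=S+e_1+\dots+e_i$.

We check that the literals given by $S_{i-1}$ and $S_i$ are linked along $e_i$. Take $(c,d)\in R_{e_i}$. If $c\in S_{i-1}$, then $d\in S_i$ by definition. If $d\in S_i$, extend $(c,d)$ to a run along all of $r$. This run ends in $S+r$, so it starts in $S+r-r=S$, and thus $c\in S_{i-1}$.

Since (U) deletes nothing, $S+r=S$. Hence $a\in S+r$, as required.

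*The result is algebraic.* Applying terms to runs with a common $k$ shows that $\overline I$ is untwisted. It is a subinstance of $I_{\mathbb X}$, so it survives, and $\overline I=I$.

*The result is Prague.* First let $p$ be a closed pattern at $x$, and put $P=\{(a,c):c\in\{a\}+p\}$. This is a subdirect subuniverse of $D_x^2$. We show that every pair $(a,c)\in P$ lies on a closed directed $P$-walk.

Choose $m\ge1$ with $P^m\circ P^m=P^m$, and let $F=\{f:(f,f)\in P^m\}$. The set $F$ is a subuniverse containing every vertex of every $P$-cycle. The restriction of $P^m$ to $F$ is a compatible preorder, so it is symmetric.

By subdirectness and finiteness, $(a,c)$ lies on a directed walk from a vertex $f$ of a cycle to a vertex $f'$ of a cycle. Moving $f$ backwards around its cycle, we can make the length a multiple of $m$. Then $(f,f')\in P^m$, so $(f',f)\in P^m$, which closes the walk.

Now consider an arc along $e$ from $(x,S)$ to $(y,T)$ inside a strong component of $\Gamma(I)$. Choose a pattern $p'$ with $T+p'\subseteq S$, and put $p=e+p'$, so that $S+p\subseteq S$. Let $(a,b)\in R_e$ with $b\in T$, and choose $c\in\{b\}+p'\subseteq S$. Then $(a,c)\in P$, so $a$ is reachable from $c$ by a $P$-walk. Hence $a\in S$.

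Thus every arc inside a strong component is a link, and (R2) deletes nothing. Literals in one strong component are then connected by links, so (R1) deletes nothing either. Lemma 5.3 applies. ∎

*Proof of Theorem 3.2.* Implement (U) as in Lemma 5.6, with links in place of arcs. Links are only added, so their components can be maintained by relabelling alone. This takes time $O(N\log N)$. Then apply Lemmas 5.10 and 5.9. ∎

## 6. Discussion

Theorem 3.1 determines the time exponent of every problem of bounded width, but it does not give a strictly linear bound. All the work outside the data structure of Theorem 4.6 takes time $O(N\log N)$, so any improvement in incremental strong components carries over. Using the combinatorial algorithm of Haeupler, Kavitha, Mathew, Sen and Tarjan [16] instead gives $O(N^{3/2})$, which is already subquadratic.

**Problem 1.** Is every CSP of bounded width solvable in time $O(N)$, or at least $N\log^{O(1)}N$?

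The following template on $\{0,1,*\}$ is a test case. It has the unary relations $\{*\}$ and $\{0,1\}$. For each Boolean 2-clause $C$, it also has the ternary relation
$$y=z=*\quad\text{or}\quad\big(y,z\in\{0,1\}\ \text{ and }\ (x\neq *\text{ or }C(y,z))\big).$$

For each $n\ge3$, consider the $n$-ary operation defined as follows. On Boolean tuples it takes the majority, breaking ties by the first entry. On other tuples it returns the first entry different from $*$, or $*$ if there is none. These are weak near-unanimity polymorphisms, so the template has bounded width by [4].

In this problem, a group of Boolean variables is forced to $*$ once its active clauses become unsatisfiable, and that activates clauses elsewhere. Solving it resembles solving many 2-SAT instances under clause insertions. We have no proof that this difficulty is unavoidable.

Our constants are exponential in the size of the template's relations, because all subsets occur as literals. Singleton arc consistency is quadratic in the input but polynomial in the template.

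**Problem 2.** Is there one algorithm for all templates of bounded width that runs in time $N^{1+o(1)}$ times a polynomial in the size of the template?

Finally, the hardness half of Corollary 3.3 is a reduction, not an unconditional lower bound. It shows that an almost-linear algorithm for any template outside bounded width would give one for sparse linear equations over some prime field.
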